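\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exactly Solvable Quasi-periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(\alpha,\lambda,E)$ be the Lyapunov exponent of the Schr\"odinger operator on $\Z$ with a real analytic potential $\lambda V(x+n\alpha)$. We prove that the restriction of $L$ to the spectrum is independent of the frequency $\alpha$, for all $\lambda$, if and only if $V$ is a ratio of two trigonometric polynomials of degree at most one, up to a substitution $x\mapsto kx$. These are the potentials of Aubry--Andr\'e and Ganeshan--Pixley--Das Sarma type.

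At a single Diophantine frequency the situation is the opposite: every analytic function sufficiently close to a positive constant is the Lyapunov exponent, on the spectrum, of some potential. The same construction gives an infinite-dimensional family of analytic potentials which have a sharp Aubry--Andr\'e transition, with no mobility edge at any coupling.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Lyapunov Exponent}
Let $V:\R/2\pi\Z\to\R$ be real analytic and non-constant. We consider the operators
\begin{equation}\label{H}
(Hu)_n=u_{n+1}+u_{n-1}+\lambda V(x+n\alpha)u_n,\qquad u\in\ell^2(\Z),\quad \lambda>0 .
\end{equation}
The frequency $\alpha$ is called irrational if $\alpha\notin2\pi\Q$. Let $\Sigma(\alpha,\lambda)$ be the union of the spectra over $x$. For irrational $\alpha$ and small real $\eps$, put
$$
L(E,\eps)=\lim_{n\to\infty}\frac1n\int\log\big\|A(x+i\eps+(n-1)\alpha)\cdots A(x+i\eps)\big\|\,dm,
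\qquad
A=\begin{pmatrix}E-\lambda V&-1\\1&0\end{pmatrix}.
$$
Here and below $dm=dx/2\pi$, and integrals are over one period unless a domain is indicated. The Lyapunov exponent is $L(\alpha,\lambda,E)=L(E,0)$.

Following Avila \cite{Av}, an energy in the spectrum is \emph{supercritical} if $L(E,0)>0$, \emph{subcritical} if $L(E,\eps)=0$ for all small $\eps$, and \emph{critical} otherwise. The first two cases are the insulating and the metallic regime. An energy separating them is a \emph{mobility edge}.

\subsection{Exact Mobility Edges}
For $V=2\cos x$, Aubry and Andr\'e \cite{AA} predicted that
\begin{equation}\label{AAformula}
L(\alpha,\lambda,E)=\max\{0,\log\lambda\},\qquad E\in\Sigma(\alpha,\lambda).
\end{equation}
Herman \cite{He} gave a short proof of the lower bound, and Bourgain and Jitomirskaya \cite{BJ} proved equality for all irrational $\alpha$. Thus the whole spectrum changes its regime at once, at $\lambda=1$. Numerical work shows that mobility edges appear when higher harmonics are added \cite{SE,HK}. Avila \cite{Av} proved that the two regimes can coexist for arbitrarily small perturbations of the critical cosine.

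Ganeshan, Pixley and Das Sarma \cite{GPD} found a potential whose mobility edge can be written down exactly, namely $2\cos x/(1-\beta\cos x)$. Their prediction was proved by Wang, Xia, You, Zheng and Zhou \cite{WXYZZ}, who computed $L$ on the spectrum. As in \eqref{AAformula}, the answer does not involve the frequency.

Let us call $V$ \emph{exactly solvable} if there is a function $\ell(\lambda,E)$ such that
$$
L(\alpha,\lambda,E)=\ell(\lambda,E)\qquad\text{for all irrational }\alpha,\ \text{all }\lambda>0,\ \text{and all }E\in\Sigma(\alpha,\lambda).
$$
No regularity of $\ell$ is required. This picture raises two questions. Which potentials are exactly solvable? Is the cosine the only potential without a mobility edge? To our knowledge, both have remained open. In this paper we answer them.

\subsection{The Classification}

\begin{Thm}\label{main}
For a non-constant real analytic potential $V$ the following are equivalent.
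\begin{enumerate}
\item[(i)] $V$ is exactly solvable.
\item[(ii)] There are an open interval $J$ and an unbounded set of couplings $\lambda$ for which
$$
L(\alpha,\lambda,E)=L(\alpha',\lambda,E)
$$
whenever $\alpha,\alpha'\in J$ are irrational and $E\in\Sigma(\alpha,\lambda)\cap\Sigma(\alpha',\lambda)$.
\item[(iii)] There are an integer $k\ge1$ and real trigonometric polynomials $p$ and $d>0$, of degree at most one, such that $V(x)=p(kx)/d(kx)$.
\end{enumerate}
\end{Thm}

The implication (iii)$\Rightarrow$(i) follows by the method of \cite{Av,WXYZZ}, and (i)$\Rightarrow$(ii) is trivial. The new part is (ii)$\Rightarrow$(iii).

The leading behaviour of $L$ as $\lambda\to\infty$ does not depend on $\alpha$, see \cite{SS,HM}. We compute the next term, which is an autocorrelation of $1/(V-E/\lambda)$. If it is constant in $\alpha$, then all its poles at complex frequencies must cancel. This forces $V$ to be, up to an affine change, the real part of a finite Blaschke product. An expansion at the two ends of the spectrum then determines the product.

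\subsection{The Case of a Single Frequency}
If the potential is allowed to depend on the frequency, the exponent can be prescribed. Call $\alpha$ \emph{Diophantine} if $|e^{in\alpha}-1|\ge\gamma|n|^{-\nu}$ for some $\gamma,\nu>0$ and all $n\ne0$.

\begin{Thm}\label{flex}
Let $\alpha$ be Diophantine. There are $\rho>2$ and $\delta>0$ with the following property. Let $a\ge1/2$, and let $\varphi$ be holomorphic in the disc $|E|<4a\rho$, with $|\varphi|\le\delta$. Then there is a real analytic $V$ such that $\Sigma(\alpha,1)\subset[-7a,7a]$ and
$$
L(\alpha,1,E)=\max\{0,\ \log a+\Re\varphi(E)\},\qquad E\in\Sigma(\alpha,1).
$$
If $\varphi$ is not constant, then $V$ is not of the form $c_0+c_1\cos(kx+\theta)$.
\end{Thm}

Take $a>1$ and $\varphi$ purely imaginary on the real axis. Then $L$ is a positive constant on the spectrum, so this property does not characterize the cosine. The case $a=1$ leads to the answer to the second question.

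\begin{Thm}\label{sharp}
Let $\alpha$ be Diophantine. There is a family of real analytic potentials, parametrized by a ball in an infinite-dimensional Banach space and pairwise distinct up to translation, for which every energy in $\Sigma(\alpha,\lambda)$ is subcritical if $\lambda<1$, critical if $\lambda=1$, and supercritical if $\lambda>1$. The only cosine in this family is $2\cos x$.
\end{Thm}

Two limitations should be noted. Theorem \ref{main} concerns the exponent itself, and we do not classify the potentials for which only its zero set is independent of $\alpha$. Theorems \ref{flex} and \ref{sharp} are not proved for Liouville frequencies.

\subsection{Example}
Put $w=e^{-ix}$ and consider a small perturbation of the critical cosine,
$$
V=2\cos x+2\Re\,(v_1w+v_2w^2+v_3w^3+\cdots).
$$
In Section \ref{secflex} we show that $L=\max\{0,\Re\Phi_V\}$ on the spectrum, where $\Phi_V$ is the holomorphic function \eqref{Phi}. To first order in the $v_k$,
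$$
\Phi_V(E)=v_1+E\,v_2+(E^2-1+2\cos\alpha)\,v_3+\cdots .
$$
The frequency first appears in the third term. This agrees with Theorem \ref{main}, since the directions $v_1$ and $v_2$ are tangent to the family $p/d$. The coefficients are real polynomials, so odd perturbations, for which the $v_k$ are imaginary, do not change $L$ to first order. Theorem \ref{sharp} shows that such deformations of the cosine exist exactly, and not only to first order.

\section{Asymptotics of the Lyapunov Exponent}

In this section we recall the results we need, verify (iii)$\Rightarrow$(i), and expand $L$ at large coupling.

\subsection{Known results}
Let $N(\alpha,E)$ be the integrated density of states of \eqref{H}, averaged over $x$. It is defined for all real $\alpha$. We use the following facts.

\begin{enumerate}
\item[(A)] For irrational $\alpha$ and real $E$, the function $\eps\mapsto L(E,\eps)$ is even, convex and piecewise affine with integer slopes. If $L(E,0)>0$ and the slope at $0^+$ vanishes, then $E$ is not in the spectrum \cite{Av}. Hence an energy in the spectrum is either subcritical or has slope at least $1$ at $0^+$.
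\item[(B)] At an irrational frequency, the top Lyapunov exponent is continuous on the space of analytic matrix-valued cocycles, singular ones included \cite{AJS}.
\item[(C)] The set $\{(\alpha,E):E\in\Sigma(\alpha,\lambda)\}$ is closed, $N$ is continuous in $(\alpha,E)$, and the support of $dN(\alpha,\cdot)$ is $\Sigma(\alpha,\lambda)$ \cite{AS}.
\item[(D)] If $E\notin\Sigma(\alpha,\lambda)$ for all $\alpha$ in an interval, then $N(\alpha,E)=j+k\alpha/2\pi$ on this interval, with fixed $j,k\in\Z$. This is the gap labelling theorem \cite{JM,DS}. Up to sign, $k$ is the degree of the unstable direction, which depends continuously on $\alpha$.
\end{enumerate}

\subsection{The solvable potentials}
Replacing $V(x)$ by $V(kx)$ amounts to replacing $\alpha$ by $k\alpha$. So it suffices to prove (iii)$\Rightarrow$(i) for $k=1$.

\begin{Prop}\label{solv}
Let $V=p/d$, and let $p_1,d_1$ be the coefficients of $w=e^{-ix}$ in $p,d$. Let $r$ be the largest modulus of a root of $y^2-(Ed_1-\lambda p_1)y+d_1^2$. Then
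$$
L(\alpha,\lambda,E)=\max\Big\{0,\ \log r-\int\log d\,dm\Big\},\qquad E\in\Sigma(\alpha,\lambda).
$$
\end{Prop}

\begin{proof}
The cocycle $d\cdot A$ is entire, so its exponent $\tilde L(\eps)$ is convex on $\R$. As $\eps\to\infty$, the cocycle $w^{-1}d\cdot A$ tends to a constant matrix of spectral radius $r>0$. By (B), $\tilde L(\eps)=\eps+\log r+o(1)$. Hence $\tilde L$ has slope at most $1$, and $\tilde L(0)\ge\log r$.

For small $\eps$ we have $\tilde L(\eps)=L(E,\eps)+\int\log d\,dm$. If $E$ is subcritical, the formula follows from $\tilde L(0)\ge\log r$. Otherwise (A) shows that the slope of $\tilde L$ equals $1$ for all $\eps>0$, so that $\tilde L(0)=\log r$.
\end{proof}

\subsection{Common energies}
To use (ii), we need energies that belong to the spectra of two different frequencies.

\begin{Lem}\label{common}
Let $I$ be a bounded open interval. For all large $\lambda$, and all $E$ outside a countable set depending on $\lambda$, the following holds. If $0<N(\alpha_0,E)<1$ for some $\alpha_0\in I$, then $E\in\Sigma(\alpha,\lambda)$ for some irrational $\alpha\in I$.
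\end{Lem}

\begin{proof}
Let $N_0$ be the distribution function of $V$, which is continuous. The hopping term has norm $2$, so
\begin{equation}\label{N0}
N_0\big((E-2)/\lambda\big)\le N(\alpha,E)\le N_0\big((E+2)/\lambda\big).
\end{equation}
For large $\lambda$, the oscillation of $N$ in $\alpha$ is therefore less than $|I|/2\pi$, uniformly in $E$.

The set $Z=\{\alpha\in I:E\in\Sigma(\alpha,\lambda)\}$ is closed in $I$. If it were empty, (D) would hold on $I$ with $k=0$, contrary to $0<N(\alpha_0,E)<1$.

The function $N(\alpha,\cdot)$ takes each value at most twice on $\Sigma(\alpha,\lambda)$. So there are only countably many $E$ such that $E\in\Sigma(\alpha,\lambda)$ and $N(\alpha,E)\in\Q$ for some rational $\alpha$. We exclude them. By (D) and continuity, an isolated point of $Z$ is then irrational. If $Z$ has no isolated point, it is uncountable. In both cases it contains an irrational frequency.
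\end{proof}

\subsection{Large coupling}
We write $E=\lambda v$ and
$$
F(x)=\frac1{V(x)-v},\qquad F_\pm(x)=F(x\pm\alpha).
$$
For a regular value $v$ in the range of $V$, put
\begin{equation}\label{Q}
Q(v,\alpha)=\Re\int_{\Im x=\eta}F(x)F(x+\alpha)\,dm ,
\end{equation}
where $\eta>0$ is small. This function is continuous in $(v,\alpha)$ and real analytic in $\alpha\in\R$. We call $\alpha_0$ \emph{admissible} for $v_0$ if no two real zeros of $V-v_0$, distinct or not, differ by $\alpha_0$ or $2\alpha_0$ modulo $2\pi$. Only finitely many frequencies modulo $2\pi$ fail to be admissible.

\begin{Prop}\label{asym}
Let $\alpha_0$ be admissible for $v_0$, and let $\alpha$ be irrational.
\begin{enumerate}
\item[(a)] Suppose that $v_0$ is a regular value in the range of $V$. Uniformly for $(v,\alpha)$ near $(v_0,\alpha_0)$,
$$
L(\alpha,\lambda,\lambda v)=\log\lambda+\int\log|V-v|\,dm-\lambda^{-2}Q(v,\alpha)+O(\lambda^{-5/2}).
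$$
\item[(b)] Suppose that $v_0=\max V=1$, and that $V=1-\kappa_j(x-x_j)^2+\cdots$ with $\kappa_j>0$ at each point $x_j$ where the maximum is attained. Put
$$
s_j(\alpha)=\frac1{1-V(x_j+\alpha)}+\frac1{1-V(x_j-\alpha)},
$$
and let $s_0$ differ from all $s_j(\alpha_0)$. Uniformly for $(s,\alpha)$ near $(s_0,\alpha_0)$,
$$
L\Big(\alpha,\lambda,\lambda+\frac s\lambda\Big)=\log\lambda+\int\log|V-1|\,dm+\frac1\lambda\sum_j\sqrt{\frac{(s-s_j(\alpha))_+}{\kappa_j}}+O(\lambda^{-3/2}).
$$
\end{enumerate}
\end{Prop}

\begin{proof}
In case (b) we have $v=1+s\lambda^{-2}$. Let $R$ be a union of small disjoint intervals centred at the real zeros $x_j$ of $V-v_0$. We choose them so that $R$ meets neither $R+\alpha$ nor $R+2\alpha$ for $\alpha$ near $\alpha_0$. Near $R$ define
$$
f=V-v-\lambda^{-2}(F_++F_-).
$$
In case (a), $f$ has one simple zero near each $x_j$, and this zero is real. In case (b) it has two zeros
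\begin{equation}\label{zeros}
x_j\pm\lambda^{-1}\sqrt{(s_j(\alpha)-s)/\kappa_j}+O(\lambda^{-2}),
\end{equation}
which are either real or complex conjugate. Take $\eps=\lambda^{-5/2}$ in case (a) and $\eps=\lambda^{-3/2}$ in case (b). In both cases $|f|\ge c\lambda^{-5/2}$ on $R+i\eps$. The integral of $1/|f|$ over $R+i\eps$ is $O(\log\lambda)$ in case (a) and $O(\lambda\log\lambda)$ in case (b).

Call a site $n$ \emph{resonant} if $x+n\alpha\in R$. Resonant sites are at distance at least $3$ from each other. Restrict $\lambda^{-1}(H-E)$, with phase $x+i\eps$, to a long interval whose endpoints are not resonant. Let $M$ be the resulting matrix and $M'$ its block on the non-resonant sites.

The diagonal of $M'$ is bounded away from zero, and its off-diagonal part is $O(\lambda^{-1})$. Expanding the logarithm gives
$$
\log|\det M'|=\sum\log|V-v|-\lambda^{-2}\Re\sum FF_+
$$
with an error $O(\lambda^{-3})$ per site. The first sum is over the non-resonant sites and the second over adjacent pairs of such sites.

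The Schur complement of $M'$ is the diagonal matrix with entries $f(x+i\eps+n\alpha)$, plus a matrix of norm $O(\lambda^{-3})$. Since $|f|\ge c\lambda^{-5/2}$, it is invertible. The logarithm of the modulus of its determinant is
$$
\sum\log|f|+O\Big(\lambda^{-3}\sum|f|^{-1}\Big),
$$
with sums over the resonant sites.

It follows that $\|M^{-1}\|$ is bounded independently of the interval. One entry of the transfer matrix over the interval is $\pm\det(\lambda M)$. The ratios of the other entries to it are, up to sign, minors of $(\lambda M)^{-1}$ of order one or two, so they are bounded. The ergodic theorems of Furstenberg--Kesten and Birkhoff now give
\begin{equation}\label{Leps}
L(E,\eps)-\log\lambda=\int_{R^c}\log|V-v|\,dm-\lambda^{-2}\Re\!\!\int\limits_{x,\,x+\alpha\notin R}\!\!FF_+\,dm+\int_R\log|f|\,dm+O(\eps),
\end{equation}
where the integrands are evaluated at $x+i\eps$.

The right side is bounded. Moreover, $L(E,h)-\log\lambda$ is bounded above for a fixed small $h>0$. By convexity, $0\le L(E,\eps)-L(E,0)\le C\eps$.

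To evaluate the last integral in \eqref{Leps}, factor out the zeros of $f$ and use
\begin{equation}\label{logint}
\int_{-r}^{r}\log|x-z|\,dx=\mathrm{const}+\pi|\Im z|+O(|z|^2),\qquad z\to0,
\end{equation}
where the remainder is real analytic in $z$. This shows that setting $\eps=0$ in the integrands changes \eqref{Leps} by $O(\eps)$.

In case (b), \eqref{zeros} and \eqref{logint} now give the result. In case (a), the last integral is a smooth function of $\lambda^{-2}$, and it equals
$$
\int_R\log|V-v|\,dm-\lambda^{-2}\,\mathrm{p.v.}\!\int_RF(F_++F_-)\,dm+O(\lambda^{-4}).
$$
The terms of order $\lambda^{-2}$ add up to $-\mathrm{p.v.}\int FF_+\,dm$. The real poles of $FF_+$ are simple and have real residues, so this principal value integral equals $Q(v,\alpha)$.
\end{proof}

\begin{Cor}\label{Qconst}
If \textup{(ii)} holds, then $Q(v_0,\alpha)$ is independent of $\alpha\in\R$ for every regular value $v_0$ in the range of $V$.
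\end{Cor}

\begin{proof}
Take admissible $\alpha_1,\alpha_2\in J$ and small intervals $I_1,I_2\subset J$ around them. Let $\lambda$ be a large coupling as in (ii). By \eqref{N0} and Lemma \ref{common}, there are $v$ with $|v-v_0|<1/\lambda$ and irrational $\alpha_i'\in I_i$ such that $\lambda v$ lies in both spectra. Proposition \ref{asym}(a) gives
$$
Q(v,\alpha_1')-Q(v,\alpha_2')=O(\lambda^{-1/2}).
$$
Let $\lambda\to\infty$, and then shrink $I_1$ and $I_2$. We obtain $Q(v_0,\alpha_1)=Q(v_0,\alpha_2)$. The claim follows by analyticity.
\end{proof}

\section{Cancellation of Poles}\label{secpoles}

Conditions (ii) and (iii) are unaffected by affine changes of $V$ and by the substitution $x\mapsto kx$. In this section and the next we may therefore assume that \emph{the range of $V$ is $[-1,1]$ and its minimal real period is $2\pi$.} Our goal here is the following statement.

\begin{Prop}\label{blaschke}
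Suppose that $Q(v,\alpha)$ is independent of $\alpha$ for every regular value $v\in(-1,1)$. Then $V(x)=\Re B(e^{ix})$ for a finite Blaschke product $B$.
\end{Prop}

We assume its hypothesis throughout the section. Points of the complex $x$-plane are taken modulo $2\pi$, and a \emph{root} is a solution of $V(x)=v$. For a simple root $x$ we write $c(x)=1/V'(x)$. This is both the residue of $F$ at $x$ and the velocity $dx/dv$ of the root.

If two branches of roots have the same imaginary part for all $v$ in a disc, then they differ by a real constant, which is a period of $V$. Hence
\begin{equation}\label{generic}
\text{distinct branches of roots have distinct imaginary parts for generic complex } v .
\end{equation}

\subsection{The functional equation}
Let $|\Im x|<h$, where $h\le\infty$, be the largest strip in which $V$ is meromorphic. Fix a regular value $v_0\in(-1,1)$ and let $v$ range over a small complex disc around it. Denote by $x_j(v)$ the continuations of the real roots of $V=v_0$. There are at least two of them.

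Choose $\eta<h/2$ and the disc so that the $x_j$ are the only roots with $|\Im x|\le2\eta$, and so that $\sigma=\max_j|\Im x_j|<\eta/8$. The other roots are called \emph{upper} or \emph{lower}, according to the sign of their imaginary part.

The functions
$$
K_\pm(t)=\int_{\Im x=\pm\eta}F(x)F(x+t)\,dm
$$
are holomorphic for $|\Im t|<\eta/2$. For real $v$ and $t$ their sum is $2Q(v,t)$. By analytic continuation, $K_++K_-$ is independent of $t$ for all $v$ in the disc.

Let $2\sigma<\Im t<\eta/2$, and move both contours to the line $\Im x=-\Im t/2$. The first contour crosses the poles $x_j$, and the second crosses the poles $x_j-t$. We obtain
\begin{equation}\label{funeq}
2K(t)-i\sum_jc(x_j)\big[F(x_j+t)-F(x_j-t)\big]=\mathrm{const},
\end{equation}
where
$$
K(t)=\int F(x-t/2)F(x+t/2)\,dm .
$$

The function $K$ is holomorphic for $2\sigma<\Im t<4\eta$. To continue it further, keep the argument of the first factor on the line $\Im x=-\eta$ and increase $\Im t$. Collecting the poles that cross this line gives
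\begin{equation}\label{Kcont}
K(t)=\int_{\Im x=-\eta}F(x)F(x+t)\,dm+i\sum_{y}\operatorname*{Res}_{x=y}F(x)F(x-t).
\end{equation}
The sum is over the upper roots $y$ with $\Im y<\Im t-\eta$. If a pole lies on the contour, we move the contour slightly. For $\Im t<h+\eta$, all arguments of $F$ in \eqref{Kcont} lie in the strip of meromorphy. Thus $K$ is meromorphic for $2\sigma<\Im t<h+\eta$.

\subsection{Meromorphic continuation of the potential}

\begin{Lem}\label{merom}
The function $V$ is meromorphic in the whole plane.
\end{Lem}

\begin{proof}
Suppose that $h<\infty$, and choose a generic complex $v$, so that $\sigma>0$. For $\Im t>0$, the term $F(x_j+t)$ in \eqref{funeq} is meromorphic up to the height $h-\Im x_j$. The term $F(x_l-t)$ is meromorphic up to the height $h+\Im x_l$. The least of these heights is $h-\sigma$. By \eqref{generic}, it is attained by at most one term of each kind.

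Suppose that it is attained by one term of each kind. Since $v$ is generic, $x_j+x_l$ is then a real constant $\theta$, so $V(\theta-x)=V(x)$. Hence $c(x_l)=-c(x_j)$ and $F(x_l-t)=F(x_j+t)$. The two terms add up to $2c(x_j)F(x_j+t)$ and do not cancel.

In every case, \eqref{funeq} expresses an extreme term through functions that are meromorphic up to a height greater than $h-\sigma$. So $F$, and with it $V$, extends meromorphically to a wider strip on one side. By Schwarz reflection it extends on the other side too. This contradicts the choice of $h$.
\end{proof}

We can now take the residue of \eqref{funeq} at a point $t$ with $\Im t>\eta$. If the roots involved are simple, \eqref{Kcont} gives
\begin{equation}\label{cancel}
2\sum_{y-y'=t}c(y)c(y')+\sum_{y-x_j=t}c(y)c(x_j)+\sum_{x_j-y'=t}c(x_j)c(y')=0 .
\end{equation}
Here $y$ runs over the upper roots and $y'$ over the lower roots.

\subsection{Absence of non-real roots}

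\begin{Lem}\label{real}
Let $v_0\in(-1,1)$ be different from the countably many critical values of the meromorphic function $V$. Then all roots of $V=v_0$ are real.
\end{Lem}

\begin{proof}
Suppose not, and let $\beta>0$ be the least positive imaginary part of a root of $V=v_0$. Take a generic complex $v$ close to $v_0$. By \eqref{generic}, there are a unique lowest upper root $y$ and a unique highest lower root $y'$. There are also a unique highest root $x_j$ and a unique lowest root $x_l$ in the central group, and $j\ne l$.

The lowest point $t$ contributing to the second sum in \eqref{cancel} is $y-x_j$. For the third sum it is $x_l-y'$. Both have height close to $\beta$, whereas the first sum starts at a height close to $2\beta$. These two contributions must therefore cancel each other:
$$
y-x_j=x_l-y',\qquad c(y)c(x_j)+c(x_l)c(y')=0 .
$$
Both relations hold on an open set of $v$, hence in the whole disc. Differentiating the first gives $c(y)+c(y')=c(x_j)+c(x_l)$. Since $c(x_j)-c(x_l)$ is not identically zero, we find
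$$
c(y')=c(x_j)\,\frac{c(x_j)+c(x_l)}{c(x_j)-c(x_l)} .
$$

The right side is real for real $v$. So $y'(v)$ moves along the line $\Im x=-\beta$ when $v$ is real. Thus $V$ is real on a segment of this line, hence on all of it. Reflection in this line and in the real axis shows that $2i\beta$ is a period of $V$.

Now take $v=v_0$. By the choice of $\beta$, all roots lie on the lines $\Im x\in\beta\Z$, where $V$ is real. So all residues $c$ are real and non-zero. Two roots that differ by $2i\beta$ have the same residue. Hence the left side of \eqref{cancel} at $t=2i\beta$ is a non-empty sum of positive numbers, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{blaschke}]
Regard $V$ as a meromorphic function of $z=e^{ix}\in\C^\times$. By Lemma \ref{real}, infinitely many values have only finitely many preimages. By Picard's theorem, $V$ is rational.

For all but countably many $v\in[-1,1]$, every preimage of $v$ in the Riemann sphere lies on the unit circle. Since $V$ is an open map, $V^{-1}([-1,1])$ is exactly the unit circle. So $V$ maps the unit disc properly to the complement of $[-1,1]$ in the sphere. The function $(B+B^{-1})/2$ maps the disc $|B|<1$ conformally onto this complement. Hence $V=(B+B^{-1})/2$ for a proper holomorphic self-map $B$ of the disc, that is, for a finite Blaschke product.
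\end{proof}

\section{The Ends of the Spectrum}

Assume (ii). By Corollary \ref{Qconst} and Proposition \ref{blaschke} we have $V=\cos\phi$, where $B(e^{ix})=e^{i\phi(x)}$ and $\phi'>0$. Let $m$ be the degree of $B$. The maximum of $V$ is attained at $m$ points $x_j$, and $\kappa_j=\phi'(x_j)^2/2$. It remains to show that $m=1$.

\begin{Lem}\label{equal}
The derivative $\phi'$ takes a single value at the points where $B=1$. It also takes a single value at the points where $B=-1$.
\end{Lem}

\begin{proof}
The functions $s_j$ of Proposition \ref{asym}(b) are meromorphic, and $s_j(\alpha)\sim2/(\kappa_j\alpha^2)$ as $\alpha\to0$. In particular, none of them is constant. For the first claim it suffices to show that they all coincide.

Suppose not. Choose a small interval $J'\subset J$ of frequencies admissible for $v_0=1$, on which the distinct functions among the $s_j$ have ranges with disjoint closures. Let $s_1$ be the lowest of them. Fix $s_0$ strictly above the range of $s_1$ and strictly below all the other ranges.

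For the phase $x=x_j$, consider the vector $u$ with
$$
u_0=1,\qquad u_{\pm1}=\frac1{\lambda\,(1-V(x_j\pm\alpha))},
$$
and all other entries zero. It satisfies $\langle(H-\lambda)u,u\rangle=s_j(\alpha)/\lambda$ and $\|u\|^2=1+O(\lambda^{-2})$. Taking $j$ with $s_j>s_0$, we see that $E=\lambda+s/\lambda$ is below the top of the spectrum when $s$ is near $s_0$ and $\lambda$ is large. It is clearly above the bottom. Thus $0<N(\alpha,E)<1$ for $\alpha\in J'$, and Lemma \ref{common} applies.

We now argue as in Corollary \ref{Qconst}, using part (b) of Proposition \ref{asym}. It follows that the coefficient of $1/\lambda$ at $s=s_0$ is constant on $J'$. But this coefficient is a positive multiple of $\sqrt{s_0-s_1(\alpha)}$, a contradiction.

The second claim is the first one for $-V$. This potential also satisfies (ii), because the substitution $u_n\mapsto(-1)^nu_n$ changes $(V,E)$ to $(-V,-E)$.
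\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Proposition \ref{solv}, only (ii)$\Rightarrow$(iii) remains. Write
$$
G=\frac{1+B}{1-B}=\frac{P_2}{P_1}
$$
with coprime polynomials $P_1,P_2$ in $z$. Each has degree $m$ and has $m$ simple zeros on the unit circle.

The residue of $G\,dz/z$ at a zero $e^{ix}$ of $P_1$ is $-2/\phi'(x)$. By Lemma \ref{equal}, these residues all equal one number $c_1\ne0$. So $G-c_1zP_1'/P_1$ has no poles on the sphere and is constant. The same argument applies to $1/G$. Therefore
$$
P_2=(c_1z\partial_z+c_2)P_1,\qquad P_1=(c_3z\partial_z+c_4)P_2,\qquad c_1c_3\ne0 .
$$
Every exponent $k$ occurring in $P_1$ satisfies the quadratic equation $(c_1k+c_2)(c_3k+c_4)=1$. The exponents $0$ and $m$ do occur, so there are no others. Hence $G$, $B$ and $V$ are functions of $z^m$. Since the minimal period of $V$ is $2\pi$, we get $m=1$.

Thus $B=e^{i\theta}(z-z_0)/(1-\bar z_0z)$ with $|z_0|<1$. On the unit circle,
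$$
V=\frac{\Re\big(e^{i\theta}(z-2z_0+z_0^2z^{-1})\big)}{|1-\bar z_0z|^2},
$$
which has the form (iii).
\end{proof}

\section{Potentials with a Prescribed Exponent}\label{secflex}

In this final section $\alpha$ is a fixed Diophantine frequency. We work on the line $\Im x=\log\rho$, where $\rho$ is large and a single Fourier mode of $V$ dominates. All constants may depend on $\alpha$, but not on $\rho$ or on $a\ge1/2$.

\subsection{A formula for the exponent}
Let $\cB$ be the Banach algebra of series $f=\sum_{k\in\Z}f_k\zeta^k$ with norm $\|f\|=\sum(1+|k|)|f_k|$. Let $\Pi$ be the projection onto the subalgebra $\cB_+$ spanned by the powers $k\ge0$. For $b\in\cB_+$ with $\|b\|\le1/20$, we consider the potential
\begin{equation}\label{Vb}
V(x)=2a\Re\big[w\,(1+b(w/\rho))\big],\qquad w=e^{-ix}.
\end{equation}
It extends holomorphically to $|\Im x|<\log\rho$. On the real line $|V|\le3a$, so $\Sigma(\alpha,1)\subset[-7a,7a]$. In the variable $\zeta=w/\rho$ we have $V=a\rho D$, where
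\begin{equation}\label{D}
D(\zeta)=\zeta\,(1+b(\zeta))+\rho^{-2}\zeta^{-1}\big(1+\bar b(\rho^{-2}\zeta^{-1})\big)
\end{equation}
and $\bar b$ is the series with conjugate coefficients.

Put $q=e^{-i\alpha}$, and adjoin to $\cB$ the shift $U$, with $Uf(\zeta)=f(q\zeta)U$. For $Y=\sum Y_nU^n$ and $s\ge0$, let $\|Y\|_s=\sum\|Y_n\|e^{s|n|}$. Let $|Y|$ be the sum of the absolute values of the coefficients of all monomials $\zeta^kU^n$ in $Y$. These are algebra norms. The coefficient $\tau(Y)$ of $\zeta^0U^0$ is a trace.

At $\lambda=1$ the operator $H/(a\rho)$ is represented by
$$
X=D+\mu\,(U+U^{-1}),\qquad\mu=\frac1{a\rho}.
$$
For $E=a\rho\,\xi$ with $|\xi|<1/2$ we have $|\zeta^{-1}(X-\xi)-1|<1$. We may therefore define
\begin{equation}\label{Phi}
\Phi_V(E)=\log a+\tau\big(\log(\zeta^{-1}(X-\xi))\big)
\end{equation}
by the power series of the logarithm. If $b$ is constant, then $\zeta^{-1}(X-\xi)-1-b$ contains only negative powers of $\zeta$. In this case $\Phi_V=\log a+\log(1+b)$ is constant.

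\begin{Lem}\label{formula}
Let $\rho$ be large and $\lambda=1$. For complex $|E|\le16a$ and $\rho/2\le e^\eps<\rho$ we have $L(E,\eps)=\eps+\Re\Phi_V(E)$. For $E$ in the spectrum,
$$
L(E,\eps)=\max\{0,\ |\eps|+\Re\Phi_V(E)\},\qquad|\eps|<\log\rho .
$$
In particular, $E$ is subcritical, critical or supercritical according as $\Re\Phi_V(E)$ is negative, zero or positive.
\end{Lem}

\begin{proof}
In the first range, $|V-E|\ge a\rho/4$ on the line $\Im x=\eps$. Expand the determinants of the truncations of $H-E$ as in Proposition \ref{asym}, now with no resonant sites and to all orders. This gives
$$
L(E,\eps)=\int_{\Im x=\eps}\log|V-E|\,dm+\Re\tau\big(\log(1+(V-E)^{-1}(U+U^{-1}))\big).
$$
The functional $\tau\circ\log$ is additive on products of elements close to $1$, and constant terms of Laurent series do not depend on the radius. So the right side equals $\eps+\Re\Phi_V(E)$.

For real $E$, fact (A) now shows that the only slopes on $\eps>0$ are $0$ and $1$. Hence $L(E,\eps)=\max\{L(E,0),|\eps|+\Re\Phi_V(E)\}$. If $E$ is in the spectrum and $L(E,0)>0$, the slope $0$ does not occur.
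\end{proof}

\subsection{Diagonalization}
The next lemma is a version of the KAM scheme of Craig \cite{Cr}, Bellissard--Lima--Scoppola \cite{BLS} and P\"oschel \cite{Po}. The model case $D=\zeta$ was studied by Sarnak \cite{Sa}. We include the proof because we need $D$ and $W$ to lie in the same Banach space.

\begin{Lem}\label{kam}
If $\|D-\zeta\|<1/4$ and $\mu$ is small, there are $W\in\cB$ and an invertible element $P$ such that
$$
P^{-1}\big(D+\mu(U+U^{-1})\big)P=W,\qquad\|W-D\|+\|P-1\|_0\le C\mu .
$$
The function $W$ depends holomorphically on $D$.
\end{Lem}

\begin{proof}
Let $\|W-\zeta\|\le1/2$, and put $d_n(\zeta)=W(\zeta)-W(q^n\zeta)$ for $n\ne0$. Since $|1-q^{nk}|\le|k|\,|1-q^n|$, we have $|d_n/(1-q^n)-\zeta|\le1/2$. So $|d_n^{-1}|\le2/|1-q^n|$. Differentiating once gives $\|d_n^{-1}\|\le C|n|^{2\nu}$.

Given a perturbation $S=\sum S_nU^n$, put $Y=-\sum_{n\ne0}d_n^{-1}S_nU^n$. Then $[W,Y]=S_0-S$, and
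$$
(1+Y)^{-1}(W+S)(1+Y)=W+S_0+S',\qquad S'=(1+Y)^{-1}(SY-YS_0).
$$
For $0<\sigma\le s$ we have $\|Y\|_{s-\sigma}\le C\sigma^{-2\nu}\|S\|_s$. As long as this is at most $1/2$, we also have $\|S'\|_{s-\sigma}\le C\sigma^{-2\nu}\|S\|_s^2$.

Start with $W=D$, $S=\mu(U+U^{-1})$ and $s=1$, and take $\sigma=2^{-j}$ at step $j\ge1$. For small $\mu$ the perturbations decay superexponentially. The norms of all the corrections $S_0$ and $Y$ add up to $O(\mu)$, so the condition $\|W-\zeta\|\le1/2$ is preserved. Each step is holomorphic in $D$, and the convergence is uniform.
\end{proof}

Apply the lemma to \eqref{D}. Then
\begin{equation}\label{Wb}
W/\zeta=1+b+O(1/\rho)\quad\text{in }\cB .
\end{equation}
So $W$ maps the unit circle, preserving orientation, onto a $C^1$ Jordan curve $\Gamma$ which surrounds the disc $|\xi|\le1/2$. The numbers $\tau(X^j)$ can be computed on the real $x$-line, so $|\tau(X^j)|\le(7/\rho)^j$. Hence the series
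$$
f(\xi)=\sum_{j\ge1}\frac{\tau(X^j)}{j\,\xi^{j}}
$$
converges for $|\xi|>7/\rho$.

\begin{Lem}\label{split}
We have $\log(W/\zeta)=f(W)+g(W)$, where $g$ is holomorphic inside $\Gamma$ and continuous up to $\Gamma$. For $|\xi|<1/2$,
$$
g(\xi)=\Phi_V(a\rho\,\xi)-\log a .
$$
\end{Lem}

\begin{proof}
Regard $\omega=\log(W/\zeta)$ as a $C^1$ function on $\Gamma$, so that $d\zeta/\zeta=dW/W-d\omega$. For $j\ge1$, integration by parts gives
$$
\frac1{2\pi i}\oint\omega\,W^{j-1}dW=\frac1{2\pi ij}\oint W^j\,\frac{d\zeta}\zeta=\frac{\tau(W^j)}j=\frac{\tau(X^j)}j .
$$
So the Cauchy integral of $\omega-f$ vanishes outside $\Gamma$. By Plemelj's formula, $\omega-f$ is the boundary value of a function $g$ holomorphic inside $\Gamma$.

Along any path $Z_t$ with $|\zeta^{-1}Z_t-1|<1$, the derivative of $\tau(\log(\zeta^{-1}Z_t))$ is $\tau(Z_t^{-1}\dot Z_t)$. This vanishes for $Z_t=P_t^{-1}(X-\xi)P_t$, where $P_t=1+t(P-1)$. Therefore
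$$
\Phi_V(a\rho\,\xi)-\log a=\frac1{2\pi i}\oint\log\frac{W-\xi}{\zeta}\,\Big(\frac{dW}W-d\omega\Big).
$$
At $\xi=0$ the right side equals $\frac1{2\pi i}\oint\omega\,dW/W=g(0)$. Its derivative in $\xi$ equals $\frac1{2\pi i}\oint d\omega/(W-\xi)=g'(\xi)$.
\end{proof}

\subsection{The inverse problem}
The domain of $g$ moves with $b$, so we do not apply the inverse function theorem to the map $b\mapsto\Phi_V$. We pull the equation back to the circle instead.

\begin{Prop}\label{inverse}
Let $\rho$ be large and $\delta$ small. For every holomorphic $\varphi$ on $|E|<4a\rho$ with $|\varphi|\le\delta$, there is exactly one $b\in\cB_+$ with $\|b\|\le1/20$ such that $\Phi_V=\log a+\varphi$.
\end{Prop}

\begin{proof}
Put
$$
\cE(b)=\log(W/\zeta)-f(W)-\varphi(a\rho W).
$$
By Lemma \ref{split}, $\cE(b)=g(W)-\varphi(a\rho W)$. So the required identity is equivalent to $\cE(b)=0$.

We claim that this already follows from $\Pi\,\cE(b)=0$. Indeed, in that case $\cE=\cE(b)$ extends holomorphically to $|\zeta|>1$ and vanishes at infinity. Let $y\in\C$ lie off the image of the unit circle under $\cE$. The winding number of $\cE-y$ is minus the number of its zeros in $1<|\zeta|\le\infty$. It is also the number of zeros of $g(\xi)-\varphi(a\rho\,\xi)-y$ inside $\Gamma$. So both numbers vanish. Thus $\cE$ maps the exterior of the circle into a $C^1$ curve. By the open mapping theorem it is constant, hence zero.

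It remains to solve $\Pi\,\cE(b)=0$. Treat $b$ and $\bar b$ in \eqref{D} as independent variables in the ball of radius $1/10$. Lemma \ref{kam}, formula \eqref{Wb} and the bound on $\tau(X^j)$ remain valid there, and $\|W^{\pm1}\|\le3$. Summing the power series of $\varphi$ and $f$, we obtain
$$
\cE(b)=\log(1+b)+r(b,\bar b),\qquad\|r\|\le C(\delta+1/\rho),
$$
where $r$ is a holomorphic function with values in $\cB$. By Cauchy's estimate, $r$ has Lipschitz constant $O(\delta+1/\rho)$ on the ball of radius $1/20$. On this ball $b-\log(1+b)$ has Lipschitz constant at most $1/19$. Hence $b\mapsto b-\Pi\,\cE(b)$ is a contraction of the ball into itself, and it has exactly one fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flex}]
Combine Proposition \ref{inverse} with Lemma \ref{formula}. If $\varphi$ is not constant, then neither is $b$. So $V$ contains the first harmonic and at least one higher harmonic.
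\end{proof}

\subsection{Potentials without a mobility edge}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\psi$ be holomorphic on $|E|<4\rho$ and real on the real axis, with $\psi(0)=0$ and $|\psi|\le\delta$. Let $V$ be given by Proposition \ref{inverse} for $a=1$ and $\varphi=i\psi$. For $\psi=0$ we get $b=0$ and $V=2\cos x$. For $\psi\ne0$ the potential is not a cosine. By the first part of Lemma \ref{formula}, the exponents $L(E,\eps)$ at complex $E$ determine $\psi$. So different $\psi$ give potentials that are not translates of each other.

The potential $\lambda V$ has the form \eqref{Vb} with $a=\lambda$ and the same $b$. For $\lambda\ge1/2$ and $|E|\le16\lambda$,
$$
\Phi_{\lambda V}(E)=\log\lambda+\tau(\log(1+Y)),\qquad Y=\zeta^{-1}\Big(D-\zeta+\frac{U+U^{-1}-E}{\lambda\rho}\Big),\qquad|Y|\le\frac1{10}.
$$
We consider three ranges of the coupling.

If $1/2\le\lambda\le2$, the spectrum lies in $[-8,8]$. For $E$ in this interval, $\lambda\partial_\lambda\Phi_{\lambda V}(E)=1+O(1/\rho)$ and $\Re\Phi_V(E)=0$. Hence $\Re\Phi_{\lambda V}(E)$ has the sign of $\lambda-1$, and Lemma \ref{formula} gives the claim.

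If $\lambda\ge2$, then $\Re\Phi_{\lambda V}\ge\log2+\log(9/10)>0$ on the spectrum. All energies in it are supercritical.

If $\lambda\le1/2$ and $E$ is in the spectrum, then $\|A\|\le3\rho/5$ in the strip $|\Im x|<\log\rho$. So $L(E,\eps)<\eps$ for $\eps$ close to $\log\rho$. By convexity the slope at $0^+$ is less than $1$, and by (A) the energy $E$ is subcritical.
\end{proof}

\begin{Rem}
These examples cannot be found among even potentials of the form \eqref{Vb}. If $V$ is even, then $b$ has real coefficients. The antilinear automorphism that fixes $\zeta$ and inverts $U$ then fixes $X$, so $\Phi_V$ is real on the real axis. If $a=1$ and the whole spectrum is critical, $\Phi_V$ vanishes on an infinite compact set, hence identically. The uniqueness in Proposition \ref{inverse} gives $V=2\cos x$.
\end{Rem}

\end{document}
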